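\documentclass[a4paper,conference]{IEEEtran}
\usepackage[cmex10]{amsmath}
\usepackage{amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{pf}[1][Proof]{\begin{trivlist}\item[\hskip\labelsep{\itshape #1.}]}{\hfill$\square$\end{trivlist}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title{Large Girth Does Not Make the Bethe Formula Exact for LDPC Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct regular binary LDPC codes, with fixed degrees and logarithmic girth, whose rate exceeds the design rate by a constant. On the binary symmetric channel at high noise their conditional entropy differs from the Bethe expression by an amount linear in the block length, at every fixed point of belief propagation. The construction starts from Tanner codes of bounded degree and logarithmic girth that have Reed--Solomon local codes of rate $R$ and global rate close to $R^2$, instead of $2R-1$. These come from the rational curves on a tower of algebraic surfaces. They also disprove the L\"uck approximation conjecture in every positive characteristic, already for free groups.
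\end{abstract}

\section{Introduction}

The loop series of Chertkov and Chernyak \cite{CC} writes the ratio between a partition function and its Bethe approximation as a sum over subgraphs without leaves. Macris and Vuffray \cite{MV1,MV2} turned it into a convergent polymer expansion. They deduced that the Bethe formula gives the conditional entropy of cycle codes, and then of other Low-Density-Parity-Check (LDPC) codes, at high noise. Small polymers are controlled there by girth and expansion, and large ones by an average over the random graph. Interpolation methods have since established the formula for wide classes of random ensembles \cite{GMU,CO}. These proofs all use the randomness of the graph, although the reasoning behind the formula uses only the absence of short cycles. Is the formula exact for \emph{every} sequence of codes with bounded degrees and growing girth?

For a useless channel, this asks whether the rank of a sparse matrix of large girth is determined by its local structure. In characteristic zero, questions of this kind are answered by L\"uck's approximation theorem \cite{Luck,JZ1}. Its analogue in characteristic $p$ is a well-known conjecture \cite{LuckS,JZ2}. It holds for amenable groups \cite{LLS}, and the relevant limit exists along towers of $p$-groups \cite{BLLS}. To our knowledge it was open for free groups, which is the case that concerns graphs of large girth. The codes we know of with a linear number of redundant checks have short cycles or growing degrees \cite{KLF,DELLM}. This includes the Tanner codes with low-rate Reed--Solomon constraints of Kopparty and Tamo \cite{KT}.

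We answer the question negatively, in three steps.
\begin{itemize}
\item \emph{There are Tanner codes of fixed degree $d$ and logarithmic girth, with Reed--Solomon local codes of rate $R$, whose rate is $R^2-O(d^{-1/2})$ or more} (Theorem \ref{tanner}). Counting constraints \cite{Tanner,SS} gives only $2R-1$, and $R^2$ is asymptotically the largest possible value.
\item \emph{For all large $l$ and all $l\le r\le l^2$ there are $(l,r)$-regular binary LDPC codes of logarithmic girth whose loop correction is extensive at high noise} (Theorem \ref{ldpc}).
\item \emph{L\"uck approximation over $\F_p$ fails for a free group, for every prime $p$} (Theorem \ref{luck}).
\end{itemize}

The redundant checks have a geometric origin. The symbols of the Tanner code sit at the crossing points of a system of rational curves on a surface. The curves form a graph of large girth, but the Riemann--Roch theorem on the surface gives more sections than a count on the graph predicts.

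The geometric ingredients are adapted from known ones. Our surfaces are moduli spaces of Drinfeld's shtukas \cite{Dr1}, and their compactness is proved by the method of \cite{Dr2,LRS,Lau}. The curves are the function field analogue of the supersingular locus of a Hilbert modular surface at an inert prime \cite{Stamm,BG}. Supersingular points on modular \emph{curves} underlie the codes of \cite{Ihara,TVZ}, and the use of curves on a surface as sparse checks appears in \cite{VZ}. We define the surfaces directly and prove what we need from general facts of algebraic geometry.

\section{Redundant checks and the Bethe expression}\label{bethe}

A matrix is $(l,r)$-\emph{regular} if it has $l$ nonzero entries in each column and $r$ in each row. Its \emph{girth} is that of its Tanner graph, and its \emph{redundancy} is the dimension of its left kernel. Let $l\le r$. A binary $(l,r)$-regular matrix with $n$ columns and redundancy $\epsilon n$ defines a code $\mathcal C$ of rate $1-l/r+\epsilon$.

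Consider the binary symmetric channel (BSC) with crossover probability $\delta\le\frac12$, and put $h=\frac12\ln\frac{1-\delta}{\delta}$. An output gives half-log-likelihoods $h_i=\pm h$ and a partition function
\[
Z=\sum_{x\in\mathcal C}\exp\Bigl(\sum_{i}h_i(-1)^{x_i}\Bigr).
\]
We have $H(X|Y)=\mathbb E\ln Z-n(1-2\delta)h$, the average being over the outputs for the zero codeword.

A system of \emph{beliefs} $b$ consists of a distribution $b_a$ on the even weight configurations of each check $a$, with consistent one-bit marginals $b_i$. Its Bethe free energy is
\begin{align*}
\ln Z_{\rm Bethe}(b)={}&\sum_aH(b_a)-(l-1)\sum_iH(b_i)\\
&+\sum_ih_i\,\mathbb E_{b_i}(-1)^{x_i}.
\end{align*}
For the beliefs of a fixed point of belief propagation this equals the message form of the Bethe free energy used in \cite{MV1}; see \cite{YFW}. In that case $Z_{\rm corr}(b)=Z/Z_{\rm Bethe}(b)$ is the sum of the loop series.

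\begin{lemma}\label{corr}
If the redundancy is at least $\epsilon n$, then for every output and every system of beliefs,
\[
\tfrac1n\ln Z_{\rm corr}(b)\ge\epsilon\ln2-2h .
\]
\end{lemma}
\begin{pf}
Any $r-1$ bits of a check determine the last one. Averaging over the omitted bit gives $H(b_a)\le(1-\frac1r)\sum_{i\in\partial a}H(b_i)$. Hence $\ln Z_{\rm Bethe}(b)\le n(1-\frac lr)\ln2+nh$. On the other hand $\ln Z\ge\ln|\mathcal C|-nh$.
\end{pf}

\section{A tower of surfaces}\label{surf}

Fix a prime $p$ and a power $q\ge5$ of $p$, and let $\K$ be an algebraic closure of $\F_q$. For $i\in\{1,2\}$ put $i'=3-i$. In intersection computations line bundles are written additively, and $\equiv$ denotes numerical equivalence.

\begin{proposition}\label{tower}
There is a tower $\cdots\to S_2\to S_1$ of connected smooth projective surfaces over $\K$, in which $S_\nu\to S_1$ is an \'etale Galois cover of degree at most $q^{4\nu}$. There are line bundles $\omega_1,\omega_2$ and nonempty smooth curves $C_1,C_2$ on $S_1$ whose pullbacks to each $S_\nu$ satisfy the following.
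\begin{itemize}
\item[(a)] The tangent bundle is the sum of two line bundles, numerically equivalent to $-2\omega_1$ and $-2\omega_2$. Moreover $C_i\equiv q\omega_{i'}-\omega_i$.
\item[(b)] Each component of $C_i$ can be identified with $\PP^1$ so that it meets $C_{i'}$ exactly in $\PP^1(\F_{q^2})$. On it $\omega_i$ has degree $q$ and $\omega_{i'}$ has degree $-1$.
\item[(c)] Let $\Gamma_\nu$ be the bipartite multigraph whose vertices are the components of $C_1$ and $C_2$, and whose edges are the points of $C_1\cap C_2$. Its girth is at least $\nu$.
\end{itemize}
\end{proposition}

The later sections use only this statement. We now define the surfaces.

Choose a set $\Sigma\subset\F_q^\times$ of four elements. Choose $\theta_1\in\F_{q^2}\setminus\F_q$ and let $\theta_2=\theta_1^q$. Put
\[
P(t)=(t-\theta_1)(t-\theta_2)\prod_{a\in\Sigma}(t-a).
\]
For a $\K$-scheme $T$, let $\Fr$ be its $q$-th power Frobenius, and let $\sigma={\rm id}\times\Fr$ act on $\PP^1_T=\PP^1_{\F_q}\times T$. Thus $\sigma$ raises coefficients to the power $q$ and fixes the coordinate $t$. For a vector bundle $\cE$ on $\PP^1_T$ and $c\in\K$, let $\cE_c$ be its restriction to $t=c$, a bundle on $T$. We have $(\sigma^*\cE)_{c^q}=\Fr^*\cE_c$.

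Given a line subbundle $\ell\subset\cE_c$, the \emph{lower modification} of $\cE$ along $\ell$ is the bundle of sections whose value at $c$ lies in $\ell$. The \emph{upper modification} is the bundle of sections with at most a simple pole at $c$ and residue in $\ell$.

In this paper a \emph{shtuka} over $T$ is a rank two bundle $\cE$ on $\PP^1_T$, of degree zero on the fibers, together with a map $\tau:\sigma^*\cE\to\cE(3\infty)$ such that
\begin{itemize}
\item[(S1)] $P^{-1}\det\tau$ is an isomorphism $\sigma^*\det\cE\to\det\cE$;
\item[(S2)] $\tau_a\circ\Fr^*\tau_a=0$ for every $a\in\Sigma$.
\end{itemize}
By (S1), near a root $c$ of $P$ the map $\tau$ is ${\rm diag}(1,t-c)$ in suitable local bases. So the kernel $K_c\subset(\sigma^*\cE)_c$ and the image $I_c\subset\cE_c$ of $\tau_c$ are line subbundles. Also, $\tau$ identifies $\cE(3\infty)$ with the upper modification of $\sigma^*\cE$ along the six lines $K_c$. Condition (S2) says that $K_a=\Fr^*I_a$ for $a\in\Sigma$.

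We write $K_i,I_i$ for the lines at $\theta_i$, and set $\omega_i=I_i^{-1}$. Both $K_i$ and $\Fr^*I_{i'}$ lie in $(\sigma^*\cE)_{\theta_i}$. We define
\begin{equation}\label{Ci}
C_i=\{K_i=\Fr^*I_{i'}\}.
\end{equation}
This is the zero scheme of the map $I_{i'}^{\otimes q}=\Fr^*I_{i'}\to I_i$ induced by $\tau$.

A \emph{level $\nu$ structure}, $\nu\ge1$, is a basis of $\cE/t^\nu\cE$ over $\cO_T[t]/t^\nu$ fixed by $u\mapsto\tau(\sigma^*u)$. Since $\tau$ is invertible at $t=0$, Lang's theorem shows that these bases form a finite \'etale torsor over $T$ under ${\rm GL}_2(\F_q[t]/t^\nu)$.

Let $\cM_\nu$ be the stack of shtukas with level $\nu$ structure. The stack of bundles on $\PP^1$ is algebraic, quasi-separated and locally of finite type \cite{LMB}. The maps $\tau$ are parametrized by a relatively affine scheme of finite type over it, and (S1), (S2) are locally closed conditions. Hence $\cM_\nu$ has the same three properties.

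The proposition follows from four lemmas. The first explains why $\Sigma$ has four elements.

\begin{lemma}\label{irred}
Let $\cE$ be a rank two bundle on the projective line over a field containing $\K$, and let $\tau:\sigma^*\cE\to\cE(3\infty)$ satisfy (S2).
\begin{itemize}
\item[(i)] No line subbundle $\cL$ satisfies $0\ne\tau(\sigma^*\cL)\subset\cL(3\infty)$.
\item[(ii)] Suppose that $\det\tau\neq0$ and that $D$ is a divisor of negative degree. Then every $\gamma:\cE\to\cE(D)$ with $\gamma\tau=\tau\,\sigma^*\gamma$ on the generic fiber is zero.
\end{itemize}
\end{lemma}
\begin{pf}
(i) Since $\deg\sigma^*\cL=\deg\cL$, a nonzero map $\sigma^*\cL\to\cL(3\infty)$ has three zeros. By (S2) it would vanish at the four points of $\Sigma$.

(ii) The determinant of $\gamma$ is a section of $\cO(2D)$, so it vanishes. If $\gamma\ne0$, its generic image defines a line subbundle that contradicts (i).
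\end{pf}

\begin{lemma}\label{smooth}
$\cM_\nu$ is a smooth algebraic space of finite type, with tangent bundle
\[
\Hom(K_1,I_1)\oplus\Hom(K_2,I_2).
\]
The subspace $C_i$ is smooth, with tangent bundle $\Hom(K_{i'},I_{i'})$.
\end{lemma}
\begin{pf}
At a geometric point $\cE\cong\cO(b)\oplus\cO(-b)$ with $b\ge0$. If $2b>3$, then $\cO(b)$ contradicts Lemma \ref{irred}(i). So $b\le1$, and $\cM_\nu$ is of finite type. If $\gamma$ is an automorphism of a geometric point, then $\gamma-1$ vanishes at $t=0$, so $\gamma=1$ by Lemma \ref{irred}(ii).

Let $T\subset\tilde T$ be affine schemes defined by an ideal of square zero, and take a point of $\cM_\nu(T)$. The Frobenius of $\tilde T$ factors through a map $\psi:\tilde T\to T$. For any lift $(\tilde\cE,\tilde\tau)$ we therefore have
\[
\sigma^*\tilde\cE=({\rm id}\times\psi)^*\cE=:\cF,\qquad \Fr^*\tilde I_c=\psi^*I_c,
\]
and neither depends on the lift. The map $\tilde\tau$ identifies $\tilde\cE(3\infty)$ with the upper modification of $\cF$ along lines $\tilde K_c\subset\cF_c$ lifting the $K_c$.

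Conversely, take any such lines and define $\tilde\cE(3\infty)$ by modification. Then $\tilde\cE$ restricts to $\cE$ on $T$, so $\sigma^*\tilde\cE=\cF$, and the inclusion of $\cF$ is a map $\tilde\tau$ satisfying (S1).

Condition (S2) prescribes $\tilde K_a=\psi^*I_a$ for $a\in\Sigma$, and level structures lift uniquely. Hence lifts have no infinitesimal automorphisms, and they correspond bijectively to lifts of the two lines $K_1,K_2$. This shows that $\cM_\nu$ has trivial automorphism group schemes, so it is an algebraic space, and that it is smooth with the stated tangent bundle. A lift of a point of $C_i$ stays in $C_i$ exactly when $\tilde K_i=\psi^*I_{i'}$, which leaves $\tilde K_{i'}$ free.
\end{pf}

\begin{lemma}\label{proper}
$\cM_\nu$ is proper.
\end{lemma}
\begin{pf}
We use the valuative criterion \cite{LMB}. Let $B\supset\K$ be a discrete valuation ring with fraction field $Q$ and uniformizer $\pi$, and let $(\cE,\tau)$ be a shtuka over $Q$. We must show that it has at most one extension to $B$, and that it has one after a finite extension of $B$. Level structures then extend uniquely, because they form a finite \'etale cover.

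Let $W$ be the generic fiber of $\cE$, a plane over $Q(t)$, and let $\varphi(w)=\tau(\sigma^*w)$. Give $Q(t)$ the Gauss absolute value. Its valuation ring $O$ is the local ring of $\PP^1_B$ at the generic point of the special fiber. Since $\PP^1_B$ is regular of dimension two, extensions of the bundle $\cE$ to $\PP^1_B$ correspond to $O$-lattices in $W$.

Let $\|\cdot\|_0$ be the maximum norm in some basis of $W$. As $\tau$ is generically invertible, $\|\varphi w\|_0/\|w\|_0^q$ lies between two positive constants. Therefore
\[
\|w\|=\lim_{j\to\infty}\|\varphi^jw\|_0^{1/q^j}
\]
exists. It is an ultrametric norm equivalent to $\|\cdot\|_0$, and $\|\varphi w\|=\|w\|^q$. The value $\|w\|$ does not depend on the basis and is unchanged when $B$ is extended.

If a lattice gives an extension of the shtuka, then in a basis of that lattice $\tau\in{\rm GL}_2(O)$, so $\|\cdot\|=\|\cdot\|_0$. The lattice is thus the unit ball of $\|\cdot\|$. This proves uniqueness.

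Vectors whose norms lie in distinct cosets of $|Q^\times|$ are linearly independent. So at most two cosets occur. They form a set stable under $q$-th powers, hence they have finite order. After adjoining a root of $\pi$ we may therefore assume that some $w$ has $\|w\|=1$.

Extend $\cE$ using the unit ball $M$. As $\varphi M\subset M$, the map $\tau$ extends to $\PP^1_B$, and it still satisfies (S2). The reduction of $\varphi$ on $M/\pi M$ is not nilpotent, because $\|\varphi^jw\|=1$ for all $j$. So the reduction of $\tau$ is nonzero, and if its generic rank were one, its image would contradict Lemma \ref{irred}(i). Hence it has generic rank two. Then $P^{-1}\det\tau$ is invertible in codimension one, and so everywhere. This is (S1).
\end{pf}

A smooth proper algebraic space of dimension two over $\K$ is a projective scheme \cite[Ch.~V]{Knutson}. So $\cM_\nu$ is a smooth projective surface, possibly disconnected.

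\begin{lemma}\label{lines}
Property (b) holds on $\cM_\nu$. Moreover, let $(\cE,\tau)$ represent a point of $C_i$. Every other point of the same component is represented by a bundle $\cE''$ with the same generic fiber, the same $\tau$ and the same level structure, such that:
\begin{itemize}
\item[(i)] $\cE''$ differs from $\cE$ at $\theta_{i'}$ and nowhere else, and $\cE''\subset\cE(\theta_{i'})$;
\item[(ii)] $\tau(\sigma^*\cE'')$ differs from $\tau(\sigma^*\cE)$ at $\theta_i$ and nowhere else.
\end{itemize}
\end{lemma}
\begin{pf}
By symmetry take $i=1$. Let $\cE'$ be the lower modification of $\cE$ along $I_2$. By \eqref{Ci}, $\sigma^*\cE'$ is the lower modification of $\sigma^*\cE$ along $K_1$. Hence $\tau$ maps $\sigma^*\cE'$ onto $\cE'$ near $\theta_2$, and onto $(t-\theta_1)\cE'$ near $\theta_1$. So $\tau'=\tau/(t-\theta_1)$ is an isomorphism $\sigma^*\cE'\to\cE'$ near both points.

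For a line $\ell\subset\cE'_{\theta_2}$, let $\cE^\ell$ be the upper modification of $\cE'$ along $\ell$. These bundles form a family over $\PP^1$ that contains $\cE$. The bundle $\sigma^*\cE^\ell$ is the upper modification of $\sigma^*\cE'$ at $\theta_1$ along $\Fr^*\ell$. It follows that $(\cE^\ell,\tau)$ is a shtuka, with
\[
I_1=\tau'(\Fr^*\ell),\qquad I_2=\cE'_{\theta_2}/\ell,\qquad K_2=\tau'^{-1}\ell .
\]
The line $K_1$ is the image of $(\sigma^*\cE')_{\theta_1}$, which is $\Fr^*I_2$. Nothing has changed at $t=0$, so we obtain a morphism $f:\PP^1\to C_1$ through the given point.

The tautological bundle $\ell$ has degree $-1$. So $f^*\omega_1$ and $f^*\omega_2$ have degrees $q$ and $-1$. In particular $f$ is not constant, and its image is a smooth rational component of $C_1$. The tangent bundle of this component has degree two. Its pullback $\Hom(K_2,I_2)$ has degree two as well. Hence $f$ is an isomorphism onto the component. Statements (i) and (ii) are now clear from the construction.

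The point $\ell$ lies on $C_2$ exactly when $\ell=\tau'\Fr^*(\tau'\Fr^*\ell)$. These are the fixed lines of a bijective $q^2$-semilinear map of the plane $\cE'_{\theta_2}$. By Lang's theorem this map fixes a basis, and in that basis its fixed lines are the points of $\PP^1(\F_{q^2})$.
\end{pf}

\begin{pf}[Proof of Proposition \ref{tower}]
Factor $P=P_1P_2$ into two cubics, with $\theta_1,\theta_2$ both roots of $P_1$. Then
\[
\cE=\cO^2,\qquad\tau=\begin{pmatrix}0&P_1\\P_2&0\end{pmatrix}
\]
is a shtuka. All four lines $K_i,I_i$ are the second coordinate axis, so with any level structure it gives a point of $C_1\cap C_2$. Let $S_1$ be a component of $\cM_1$ containing such a point, and let $S_{\nu+1}$ be a component of $\cM_{\nu+1}$ above $S_\nu$. Since $\cM_\nu\to\cM_1$ is a torsor under a group of order $q^{4(\nu-1)}$, the covers are as stated.

The bundle $\det\cE$ has degree zero on the fibers, so it is pulled back from a line bundle $\mathcal D$ on $S_\nu$. By (S1) we have $\mathcal D^{\otimes q}\cong\mathcal D$, so $\mathcal D\equiv0$. Now $K_i\otimes I_i\cong\mathcal D^{\otimes q}$, whence $\Hom(K_i,I_i)\equiv-2\omega_i$. Together with Lemma \ref{smooth} and the definition of $C_i$ this gives (a). Property (b) is in Lemma \ref{lines}.

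For (c), suppose $\Gamma_\nu$ has a cycle of length $2j<\nu$. Its edges are points $z_0,\dots,z_{2j}=z_0$, and consecutive points lie on a common component, alternately of $C_1$ and of $C_2$. By Lemma \ref{lines} they are represented by bundles $\cE^0,\dots,\cE^{2j}$ with a common generic fiber, a common $\tau$ and a common level structure, and
\[
\cE^{2j}\subset\cE^0(j\theta_1+j\theta_2).
\]
As $z_{2j}=z_0$, there is an isomorphism $\gamma:\cE^0\to\cE^{2j}$ that commutes with $\tau$ and is congruent to $1$ modulo $t^\nu$. Apply Lemma \ref{irred}(ii) to $\gamma-1$, with the divisor $j\theta_1+j\theta_2-\nu\cdot0$. It gives $\gamma=1$, so $\cE^{2j}=\cE^0$.

Now consider the tree of homothety classes of lattices at $\theta_1$ \cite{Serre}. For each $u$, the stalks of $\cE^u$ and $\tau(\sigma^*\cE^u)$ are the two ends of an edge $e_u$ of this tree. By Lemma \ref{lines}, a step along $C_1$ keeps the first lattice and changes the second. A step along $C_2$ keeps the second and changes the first. A changed lattice keeps its determinant, so its homothety class changes. Thus $e_0,\dots,e_{2j}$ is a path without backtracking in a tree, and $e_{2j}\ne e_0$. This is a contradiction.
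\end{pf}

\section{Tanner codes above the counting bound}

Put $d=q^2+1$. As for a cycle code, we place one symbol on each edge of a $d$-regular graph, but the symbols now lie in a finite field $F\supset\F_{q^2}$. A \emph{Reed--Solomon constraint of degree} $D<d$ at a vertex $a$ requires the symbols on $\partial a$ to be
\[
\bigl(c_{a,e}\,f(x_{a,e})\bigr)_{e\in\partial a}
\]
for some binary form $f$ of degree $D$ over $F$. Here the $c_{a,e}\in F^\times$ are fixed, and the fixed vectors $x_{a,e}$ represent the $d$ points of $\PP^1(\F_{q^2})$. This local code has rate $R=(D+1)/d$, and any $D+1$ of its coordinates form an information set. The \emph{Tanner code} is the set of words that satisfy all the constraints. A cover of the graph inherits the constraints.

\begin{theorem}\label{tanner}
Let $q\ge5$ be a prime power and let $3\le k\le q-2$. The graphs $\Gamma_\nu$ are connected, $d$-regular and bipartite. They form a tower of Galois covers of $\Gamma_1$, of degree at most $q^{4\nu}$ and girth at least $\nu$. There are Reed--Solomon constraints of degree $D=k(q-1)$ on $\Gamma_1$, over a finite field $F$, such that the Tanner code $\cT_\nu$ on every $\Gamma_\nu$ has rate at least
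\[
\frac{(k-1)^2}{d}=2R-1+\frac{(q-k)^2}{d}.
\]
\end{theorem}
\begin{pf}
We work on $S_\nu$. By (b), $\Gamma_\nu$ is $d$-regular, so $C_1$ and $C_2$ have the same number $v$ of components. Also $\omega_i\cdot C_i=qv$ and $\omega_i\cdot C_{i'}=-v$. By (a) we have $(q^2-1)\omega_i\equiv C_i+qC_{i'}$. Therefore
\[
\omega_1^2=\omega_2^2=0,\qquad\omega_1\cdot\omega_2=v .
\]

Let $\omega=\omega_1+\omega_2$ and $C=C_1+C_2$, so that $C\equiv(q-1)\omega$. On each component of $C$ the degree of $\omega$ is $q-1$. Since $C$ is effective, $\omega$ has nonnegative degree on every curve. As $\omega^2=2v>0$, a line bundle numerically equivalent to a negative multiple of $\omega$ has no nonzero section.

If $C$ were the union of two disjoint nonempty curves, both would have positive self-intersection, against the Hodge index theorem. So $\Gamma_\nu$ is connected. Since $\PP^1$ is simply connected, each component of $C$ maps isomorphically to its image in $S_1$. Hence $\Gamma_\nu\to\Gamma_1$ is a Galois cover with the same group as $S_\nu\to S_1$.

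By (a), the canonical class is numerically $2\omega$, and $c_1^2=8v$, $c_2=4v$. Noether's formula gives $\chi(\cO)=v$. For $L=k\omega$, Riemann--Roch gives
\[
\chi(L)=v+\tfrac12k(k-2)\,\omega^2=(k-1)^2v .
\]
Since $k>2$, Serre duality shows that $H^2(L)=0$. Thus $\dim H^0(L)\ge(k-1)^2v$.

The bundle $L$ has degree $D<d$ on each component of $C$. A section that vanishes on $C_1\cap C_2$ therefore vanishes on $C$. It is then a section of $L-C\equiv(k-q+1)\omega$, and is zero because $k<q-1$. So evaluation on $C_1\cap C_2$ is injective on $H^0(L)$.

On $S_1$, identify $L$ with $\cO(D)$ on each component of $C$, and choose a basis of its fiber at each point of $C_1\cap C_2$. Evaluation on a component then takes the form of a Reed--Solomon constraint. The finitely many constants $c_{a,e}$ lie in a finite field $F$. Pulling these choices back to $S_\nu$ embeds $H^0(L)$ in $\cT_\nu\otimes_F\K$. Since $\Gamma_\nu$ has $dv$ edges, the bound follows.
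\end{pf}

The bound equals $R^2-O(d^{-1/2})$. No simple $d$-regular bipartite graph does asymptotically better. Indeed, select each left vertex with probability $R$ and reveal an information set at it. A right vertex then lacks on average $O(\sqrt d)$ symbols of an information set. So the rate is at most $R^2+O(d^{-1/2})$.

\section{Regular LDPC codes over the BSC}

Writing the Reed--Solomon constraints as single parity checks creates short cycles. In this section we obtain ordinary LDPC codes by a different route.

\begin{theorem}\label{ldpc}
For every prime $p$ there is an $l_0$ with the following property. For all $l\ge l_0$ and $l\le r\le l^2$ there are $\epsilon,c>0$ and $(l,r)$-regular matrices of zeros and ones, with $n\to\infty$ columns and girth at least $c\ln n$, whose redundancy over $\F_p$ is at least $\epsilon n$.

For $p=2$ the corresponding codes have rate at least $1-l/r+\epsilon$. On the BSC they satisfy
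\[
\tfrac1n\ln Z_{\rm corr}\ge\epsilon\ln2-2h
\]
for every output and every fixed point of belief propagation.
\end{theorem}

Thus, on an interval of noise levels next to $\delta=\frac12$, the conditional entropy per bit stays above the Bethe expression by a constant, however the fixed point is chosen.

Let $q$ be the largest power of $p$ with $d=q^2+1\le l$. Put
\begin{align*}
m&=\lceil24\ln d\rceil,& k&=\lfloor q/m\rfloor,\\
\rho&=(8m^2)^{-m},&\beta&=d^4(2/q)^{m/4}.
\end{align*}
Note that $\beta^{1/m}\le e^{1/6}(2/q)^{1/4}$. If $l_0$ is large enough, then $r\le d^3$, $3\le k\le q-2$, and
\begin{equation}\label{param}
(k-1)^2/d\ge1/(8m^2),\qquad\beta\le\rho/6 .
\end{equation}

Let $\Gamma_\nu$ have sides $V_1,V_2$ and edge set $E$. We call the elements of $E^m$ \emph{points}, and put $N=|E|^m$. By Theorem \ref{tanner} and \eqref{param}, the tensor power $\cT_\nu^{\otimes m}$ is a space of functions on the points of dimension at least $\rho N$.

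A Hamming ball of radius $m/4$ contains at most a fraction $e^{-m/8}\le d^{-3}$ of $\{1,2\}^m$. We can therefore choose greedily $s^1,\dots,s^r\in\{1,2\}^m$ at mutual distances at least $m/4$. A \emph{box of class} $j$ is a set $\partial a_1\times\dots\times\partial a_m$ with $a_i\in V_{s^j_i}$. The boxes of each class partition the points. Each box is identified with $\PP^1(\F_{q^2})^m$.

Let $A\subset{\rm PGL}_2(\F_{q^2})$ be a cyclic group of order $d$ acting simply transitively on $\PP^1(\F_{q^2})$. For each box choose $\mu_1,\dots,\mu_m\in{\rm PGL}_2(\F_{q^2})$ uniformly, all choices being independent. Let $\alpha\in A$ act on the box by $\mu_i\alpha\mu_i^{-1}$ in coordinate $i$. We call the orbits \emph{diagonals}. A diagonal has $d$ points, and a point lies on $r$ diagonals, one of each class. Points will index rows and diagonals will index columns.

The proof of the theorem rests on three lemmas.

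\begin{lemma}\label{diag}
For every diagonal $y$ there are nonzero coefficients $H_{xy}$, $x\in y$, such that $\sum_{x\in y}z_xH_{xy}=0$ for all $z\in\cT_\nu^{\otimes m}$. They can be taken in a finite field $F'\supset F$ that depends neither on $\nu$ nor on the random choices.
\end{lemma}
\begin{pf}
As $A$ is abelian and simply transitive, a diagonal has the form $\{(\mu_i\alpha_iu)_{i\le m}:u\in\PP^1(\F_{q^2})\}$ with $\alpha_i\in A$. On it a pure tensor is, up to fixed nonzero factors, a product of $m$ forms of degree $D$ in $u$. We have $mD\le q(q-1)\le d-2$. So all restrictions lie in a Reed--Solomon code of dimension less than $d$. The dual of this code has no coordinate that vanishes identically, so over $\K$ it has a word of full support. Only finitely many such codes occur, since the constraints come from $\Gamma_1$.
\end{pf}

\begin{lemma}\label{cycles}
For some outcome of the random choices, the incidence graph of points and diagonals has a set of at most $\beta N$ edges that meets every cycle of length less than $2\nu$.
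\end{lemma}
\begin{pf}
Consider a point $x_0$, classes $j_0,\dots,j_w$, and elements $\alpha_1,\dots,\alpha_w\in A\setminus\{1\}$. We require $1\le w\le\nu-2$, and that cyclically consecutive classes be distinct. Define $x_u=\alpha_ux_{u-1}$, using the action in the box $B_u$ of class $j_u$ that contains $x_{u-1}$. We call these data a \emph{return} if $B_1,\dots,B_w$ are distinct and $x_0,x_w$ lie in one box of class $j_0$.

Every cycle of length less than $2\nu$ contains a return. Indeed, consecutive diagonals of the cycle have different classes. In the periodic sequence of their boxes, take two equal boxes that are as close as possible. The part of the cycle between them is a return. Taking the first edge of each return, we see that it suffices to bound the expected number of returns by $\beta N$.

Fix the data. For $\alpha\ne1$ and uniform $\mu$, the element $\mu\alpha\mu^{-1}$ sends a given point of $\PP^1(\F_{q^2})$ to a uniform point among the $q^2$ others. Distinct boxes carry independent choices. So the probability of a return is at most the probability that the following walk ends in the class $j_0$ box of $x_0$. At step $u$ each coordinate $i$, independently, moves to a uniformly chosen other edge at its endpoint on side $s_i^{j_u}$.

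Fix a coordinate $i$ and put $j_{w+1}=j_0$. For $0\le u\le w$, let $a_u$ and $a_{u+1}$ be the endpoints of the $i$-th coordinate of $x_u$ on the sides $s^{j_u}_i$ and $s^{j_{u+1}}_i$. The two definitions of each $a_u$ agree. The sequence $a_0,\dots,a_{w+1}$ is a walk on $\Gamma_\nu$ that moves exactly when the side changes. Let $c_i<\nu$ be its number of moves.

We need $a_{w+1}=a_0$. Since the girth is at least $\nu$, the walk must then also close on the universal covering tree. There, $c_i/2$ of its moves go towards $a_0$. Such a move has $u\ge1$, and given the past it prescribes the edge chosen at step $u$. It therefore has conditional probability at most $q^{-2}$. Summing over the positions of these moves bounds the probability for coordinate $i$ by $(2/q)^{c_i}$.

The coordinates are independent, and $\sum_ic_i\ge(w+1)m/4$ by the choice of the $s^j$. The expected number of returns is thus at most
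\[
N\sum_{w\ge1}\bigl(rd\,(2/q)^{m/4}\bigr)^{w+1}\le N\sum_{w\ge1}\beta^{w+1}\le\beta N .
\]
\end{pf}

\begin{lemma}\label{untwist}
Let $H$ be an $(l,r)$-regular matrix over $F'$. Its Tanner graph has a cover of degree $|F'|-1$ whose matrix of zeros and ones has, over $\F_p$, at least the redundancy of $H$.
\end{lemma}
\begin{pf}
For $u\in F'^\times$ and $H_{xy}\ne0$, join the column $(y,u)$ to the row $(x,H_{xy}u)$. If $z$ is in the left kernel of $H$, then $\tilde z_{(x,u)}=z_xu$ is in the left kernel of the new matrix over $F'$. A matrix of zeros and ones has the same rank over $F'$ and over $\F_p$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{ldpc}]
Let
\[
g=\min\Bigl(2\nu,\Bigl\lfloor\frac{\ln N}{2\ln r}\Bigr\rfloor-2\Bigr),
\]
so that $r^{g+2}\le\sqrt N$. By Theorem \ref{tanner}, $N\to\infty$ and $\ln N=O(\nu)$ as $\nu\to\infty$. Hence $g$ is at least a constant times $\ln N$.

Take the matrix $H$ of Lemma \ref{diag} for the outcome of Lemma \ref{cycles}. It has $N$ rows and $rN/d$ columns. Delete the edges given by Lemma \ref{cycles}, so that the girth is at least $g$. We complete this graph to an $(l,r)$-regular one in two stages, following Erd\H{o}s and Sachs \cite{ES}. All new edges get the coefficient $1$.

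First add $(l-d)N/d$ empty rows; this is an integer because $d$ divides $|E|$. As long as possible, join a new row of degree less than $r$ to a column that has fewer than $l-d$ new neighbors and is at distance at least $g$ from it. The girth remains at least $g$. If a new row is still incomplete at the end, all columns lacking new neighbors are within distance $g$ of it. So at most $r^{g+2}\le\sqrt N$ of these edges are missing. In all, the graph now lacks at most $\beta N+\sqrt N$ edges, and the total deficits of rows and columns are equal.

Next, let $x$ be an incomplete row and $y$ an incomplete column. At most $2\sqrt N$ edges have an endpoint within distance $g$ of $\{x,y\}$. Take any other edge $x'y'$, with $x'$ a row, and replace it by $xy'$ and $x'y$. A new cycle contains either an old path from $\{x,y\}$ to $\{x',y'\}$, or an old path from $x'$ to $y'$ other than the removed edge. So the girth is still at least $g$. Repeating this at most $\beta N+\sqrt N$ times gives an $(l,r)$-regular matrix.

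Extend the words of $\cT_\nu^{\otimes m}$ by zero on the new rows. They annihilate every column whose entries in the old rows were not changed. At most $3\beta N+2\sqrt N$ columns were changed there. By \eqref{param}, the redundancy is at least
\[
\rho N-3\beta N-2\sqrt N\ge\rho N/3
\]
for large $\nu$.

Finally apply Lemma \ref{untwist}. A cover keeps the degrees and does not decrease the girth. The number of columns becomes $n=(|F'|-1)rN/d$, a fixed multiple of $N$. This proves the first part, and Lemma \ref{corr} gives the second.
\end{pf}

\section{L\"uck approximation in characteristic $p$}

Let $\Pi$ be a group. A \emph{residual chain} is a decreasing sequence of normal subgroups $\Pi_\nu$ of finite index with trivial intersection. Let $M$ be a matrix over a group algebra $F[\Pi]$. For a finite quotient $G$ of $\Pi$, it acts on column vectors over $F[G]$, and we put
\[
\kappa(M,G)=\frac{\dim_F\ker M}{|G|}.
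\]
The L\"uck approximation conjecture over $F$ asserts that $\kappa(M,\Pi/\Pi_\nu)$ converges to a limit that does not depend on the residual chain \cite{LuckS,JZ2}.

\begin{theorem}\label{luck}
For every prime $p$ there are a finitely generated free group $\Pi$, a matrix $M$ over $\F_p[\Pi]$, and two residual chains $(\Pi_\nu)$, $(\Pi'_\nu)$ such that
\[
\inf_\nu\kappa(M,\Pi/\Pi_\nu)>0,\qquad\lim_{\nu\to\infty}\kappa(M,\Pi/\Pi'_\nu)=0 .
\]
\end{theorem}

The second chain is handled by known devices: generic twists as in \cite{Friedman}, and monotonicity along $p$-covers as in \cite{BLLS}.

\begin{pf}
Apply Theorem \ref{tanner} with a power $q\ge5$ of $p$ and $k=3$. Then $2(D+1)\le d$. It suffices to find $M$ over the finite field $F$, since restriction of scalars multiplies $\kappa$ by $[F:\F_p]$.

Let $\Pi=\pi_1(\Gamma_1)$ and fix a spanning tree. Put $t_e=1$ on its edges, and let the remaining $t_e$ be the associated free generators, say $b$ in number. The matrix $M$ has $D+1$ columns for each vertex $a$, indexing the coefficients of a form $f_a$. For each edge $e=aa'$ with $a\in V_1$ it has the row
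\[
c_{a,e}f_a(x_{a,e})-t_e\,c_{a',e}f_{a'}(x_{a',e}).
\]
Its kernel over $F[G]$ is isomorphic to the Tanner code on the cover with group $G$. The subgroups $\Pi_\nu=\pi_1(\Gamma_\nu)$ are normal and decreasing. Their intersection is trivial because the girth tends to infinity. Theorem \ref{tanner} gives the first assertion.

For the second, we first treat the $t_e$ of all edges as commuting variables. Split $\Gamma_1$ into $d$ perfect matchings. Assign the edges of $D+1$ matchings to their endpoints in $V_1$, and those of $D+1$ other matchings to their endpoints in $V_2$. The assigned rows form a square submatrix, with determinant $\Delta$. Consider the product of the $t_e$ over the edges assigned to $V_2$. Its coefficient in $\Delta$ is, up to sign, a product of determinants of information sets, so it is nonzero.

Thus $\Delta\neq0$ at some point with all $t_e\in\K^\times$. Rescaling the rows and the blocks of columns makes $t_e=1$ on the spanning tree. Hence $\Delta$ is a nonzero polynomial in the $b$ generators.

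Let $\Pi'_0=\Pi$ and $\Pi'_{\nu+1}=(\Pi'_\nu)^p[\Pi'_\nu,\Pi'_\nu]$. This is a residual chain, because free groups are residually finite $p$-groups. The $p$-group $G=\Pi/\Pi'_\nu$ maps onto $\bar G=(\mathbb Z/p^\nu)^b$, with some kernel $U$. All composition factors of $F[U]$ are trivial. Inducing to $G$ gives a filtration of $F[G]$ with $|U|$ quotients isomorphic to $F[\bar G]$. Therefore $\kappa(M,G)\le\kappa(M,\bar G)$.

With $y_e=t_e-1$ we have $F[\bar G]=F[y]/(y_e^{p^\nu})_e$. Let $\prod_ey_e^{n_e}$ be the lexicographically smallest monomial of $\Delta$. For large $\nu$, comparing smallest monomials shows that multiplication by $\Delta$ on $F[\bar G]$ has rank at least $\prod_e(p^\nu-n_e)$. Its kernel thus has dimension $o(|\bar G|)$. By Cramer's rule $\Delta$ annihilates each coordinate of a vector in $\ker M$. Hence $\kappa(M,\bar G)\to0$.
\end{pf}

\section{Conclusion}

The codes of Theorem \ref{ldpc} have no polymer of size less than $c\ln n$, yet their loop series is exponentially large. Any proof of the Bethe formula for LDPC codes must therefore use more than the local structure of the graph, as the estimate of large polymers in \cite{MV1,MV2} does.

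Our degrees are large and our constant $\epsilon$ is very small. The argument does not decide whether the same phenomenon occurs for degrees such as $(3,6)$. It also leaves open whether L\"uck approximation holds along chains of $p$-power index.

\end{document}
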